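\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{On the number of periodic orbits of a semisimple group in an arithmetic quotient}
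\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an arithmetic lattice in a semisimple Lie group $G$, and let $H\subset G$ be a semisimple subgroup with finite centralizer and no compact factors. Under a condition on the normalizer of $H$, which holds for instance for all symmetric subgroups, we show that the number of periodic $H$-orbits of volume at most $T$ is either identically zero or equal to $T^a$ up to powers of $\log T$. The exponent $a$ is rational and depends only on the complexification of $(G,H)$. For a smaller class of subgroups we obtain an asymptotic formula.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Gamma$ be a lattice in a semisimple Lie group $G$, and let $H\subset G$ be a closed connected subgroup with a fixed Haar measure. An orbit $\Gamma gH$ is \emph{periodic} if $\Gamma\cap gHg^{-1}$ is a lattice in $gHg^{-1}$. Write $\cN(T)$ for the number of periodic orbits of volume at most $T$. For the diagonal subgroup of $\mathrm{PSL}_2(\R)$ these orbits are closed geodesics, and the theorem of Huber and Selberg states that $\cN(T)\sim e^T/T$.

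Now suppose that $H$ is semisimple, with finite centralizer and no compact factors. Periodic orbits then give totally geodesic submanifolds of the locally symmetric space of $\Gamma$. Einsiedler, Margulis and Venkatesh \cite[\S10]{EMV} proved that $\cN(T)$ is polynomially bounded for congruence lattices, and Sanchez and Seong \cite[Theorem 5]{SS} obtained $\cN(T)\ll T^D$ with $D$ depending only on $\dim G$. For $\mathrm{PSL}_2(\R)\subset\mathrm{PSL}_2(\C)$, Mohammadi and Oh \cite{MO} proved $\cN(T)\ll T^{5+\varepsilon}$ and pointed out that the exponent should be $1$. The formula $\cN(T)\sim cT$, suggested by Sarnak \cite{Sar}, is known for certain Bianchi groups \cite{Jung,Lee}. We determine the true exponent, for groups of any rank and subgroups of any codimension, under a condition on the normalizer of $H$.

Let $\bG$ be a simply connected semisimple $\Q$-group, none of whose $\Q$-simple factors is compact over $\R$. Write $\bG(\R)=G\times U$, where $U$ is compact and $G$ has no compact factors, and view $\bG(\Q)$ as a subgroup of $G$. Let $\Gamma\subset G$ be commensurable with $\bG(\Z)$. Up to isogeny, every arithmetic lattice arises in this way. \emph{Throughout, $H\subsetneq G$ is connected and semisimple, with finite centralizer and no compact factors.} Let $G_\C$ be the simply connected complexification of $G$, and let $H_\C$ be the Zariski closure of $H$ in it. The group $W=N_{G_\C}(H_\C)/H_\C$ is finite, and our condition is
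\begin{equation}\tag{$*$}\label{star}
W\text{ is abelian and acts nilpotently on }\pi_1(H_\C).
\end{equation}
The second part means that $\pi_1(H_\C)$ has a $W$-stable filtration with trivial action on the quotients.

\begin{theorem}\label{thm1}
Assume \eqref{star}, and let $a=a(G_\C,H_\C)$ be the rational number defined in \eqref{defa}. If $\Gamma\backslash G$ contains a periodic $H$-orbit, then $a>0$, and there is a constant $C$ such that
\[
\frac{T^a}{\log T}\ll \cN(T)\ll T^a(\log T)^C
\]
for all large $T$. In particular, $\lim\log\cN(T)/\log T$ exists and is the same for all such lattices.
\end{theorem}

\begin{theorem}\label{thm2}
Assume that $H_\C$ is simply connected, and that its normalizer is generated by $H_\C$ and the center of $G_\C$. Let $\Gamma=\bG(\Q)\cap K$, where $K\subset\bG(\A_f)$ is a compact open subgroup. If $\Gamma\backslash G$ contains a periodic $H$-orbit, then there are real numbers $c>0$ and $b\geq1$ such that
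\[
\cN(T)\sim c\,T^a(\log T)^{b-1}.
\]
\end{theorem}

\begin{theorem}\label{thm3}
\begin{enumerate}
\item Suppose that $H_\C$ is the fixed group of an involution of $G_\C$. Write the sum of the positive restricted roots of $G_\C/H_\C$, taken with multiplicities, as $\sum k_i\alpha_i$ in terms of the simple ones. Then $a=2/\min_i k_i$.
\item For the diagonal subgroup $\SL_2(\R)\subset\SL_2(\R)^n$, $n\geq 2$, we have $a=\max\{1,(n-2)/3\}$.
\end{enumerate}
\end{theorem}

For example, the space of unimodular lattices in $\R^n$, $n=p+q\geq3$, $pq>0$, contains $T^{2/(n-1)+o(1)}$ periodic $\mathrm{SO}(p,q)^\circ$-orbits of volume at most $T$. The exponent is $1/(n-1)$ for every noncompact real form of $\SL_n(\C)$, and $1/(2n-2)$ for $\mathrm{Sp}_{2n}(\R)\subset\SL_{2n}(\R)$. Part (2) counts diagonal Shimura curves on Hilbert modular varieties, and shows that $a$ can be arbitrarily large.

\begin{remark}
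Condition \eqref{star} holds whenever the center of $G_\C$ maps onto $W$, as it does for a principal $\SL_2$. It also holds for the fixed group of an involution $\theta$. Indeed, $g\mapsto g^{-1}\theta(g)$ embeds $W$ in the center, and $\pi_1(H_\C)$ has order at most $2$ when the symmetric pair is irreducible. So Theorem \ref{thm1} covers all the examples listed in \cite[\S1.2]{EMV}. Theorem \ref{thm2} covers real forms of complex groups, diagonal subgroups, $\mathrm{Sp}_{2n}\subset\SL_{2n}$, $G_2\subset\SL_7$, and the irreducible $\SL_2\subset\SL_{2n}$.
\end{remark}

\begin{remark}
We do not treat pairs that violate \eqref{star}. For $\SL_2(\R)^n\subset\mathrm{Sp}_{2n}(\R)$ one has $W=S_n$, and the problem involves counting totally real fields of degree $n$. When $W$ acts on $\pi_1(H_\C)=\Z/3\Z$ by inversion, it involves $3$-torsion in class groups of quadratic fields.
\end{remark}

\begin{remark}
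Irreducible non-arithmetic lattices occur only in groups locally isomorphic to $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$. There our subgroups $H$ are maximal, and $\cN(T)$ is bounded by \cite{BFMS1,BFMS2}.
\end{remark}

To prove Theorem \ref{thm1}, we parametrize periodic orbits by rational points on the variety $Y$ of conjugates of a $\Q$-subgroup. We then show that the volume of an orbit is $\disc^{1/2+o(1)}$, where $\disc$ is its discriminant. This sharpens the polynomial comparison in \cite[Proposition 17.1]{EMV}. It converts the local counting problem into a $p$-adic integral on a compactification of $Y$, of the kind studied in \cite{CT,GO}. Integral and adelic orbits are compared by Galois cohomology, as in \cite{BR}. In contrast with \cite{GO}, the set $Y(\Q)$ usually consists of infinitely many $\bG(\Q)$-orbits, and we have to count across all of them.

For Theorem \ref{thm2} we write each volume exactly as an Euler product and apply a Tauberian theorem, as was done for Bianchi groups in \cite{Jung}. The sum over the $\bG(\Q)$-orbits is evaluated by duality, a technique used in \cite{FLN,AO}.

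\section{Preliminaries}
By a \emph{pair} $(\bG,\bL)$ over a field of characteristic zero we mean a simply connected semisimple group together with a connected semisimple subgroup having finite centralizer. Let $\bN$ be the normalizer of $\bL$, let $W=\bN/\bL$, and let $\mu$ be the kernel of the simply connected cover of $\bL$. We use $\mu$ in place of $\pi_1$ to make sense of \eqref{star} for a pair. Put
\[
X=\bG/\bL,\qquad Y=\bG/\bN,\qquad h=\dim\bL,\qquad \nu=\dim Y.
\]
A point $y\in Y$ is a conjugate $\bL_y$ of $\bL$, with Lie algebra $\fl_y\subset\fg=\Lie\bG$ and normalizer $\bN_y$. The base point is denoted by $y_0$.

The map $y\mapsto\wedge^h\fl_y$ embeds $Y$ in $\mathbb P(\wedge^h\fg)$. The Killing form $B$ of $\fg$ induces a quadratic form $Q$ on $\wedge^h\fg$. Since $B$ is nondegenerate on $\fl_y$, we have $Y\subset\{Q\neq0\}$. The determinant of $B$ on $\fl_y^\perp\cong T_yY$ is a nowhere vanishing invariant section $\Omega$ of the square of the canonical bundle of $Y$.

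Assume $\nu>0$. Choose a smooth projective compactification $\overline Y$ of $Y$, with strict normal crossings boundary, to which the map to $\mathbb P(\wedge^h\fg)$ extends. Let $D_i$ be the geometric components of the boundary. Write the pullback of the divisor $\{Q=0\}$ as $\sum d_iD_i$, and write $\operatorname{div}\Omega=-\sum r_iD_i$.

\begin{lemma}\label{lema}
All $d_i$ are positive. The number
\begin{equation}\label{defa}
a(\bG,\bL)=\max_i\frac{r_i}{d_i}-1
\end{equation}
does not depend on $\overline Y$, and is unchanged by extensions and automorphisms of the ground field. For a product of pairs it is the maximum over the factors with $\nu>0$.
\end{lemma}
\begin{proof}
Let $w$ span $\wedge^h\fl_{y_0}$ over the algebraic closure, with $Q(w)=1$. As $\bL$ fixes $w$ and has finite index in its normalizer, the orbit $\bG w$ is closed \cite[Corollaire 3]{Luna}. The affine quadric $\{Q=1\}$ is finite over $\{Q\ne0\}\subset\mathbb P(\wedge^h\fg)$, so $Y$ is closed in the latter. Hence $d_i>0$.

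The number \eqref{defa} is the least $t$ for which $E_t=(1+t)\sum d_iD_i+\operatorname{div}\Omega$ is effective. Let $f:\overline Y'\to\overline Y$ be a morphism of compactifications, with ramification divisor $R\geq0$. Then $E'_t=f^*E_t+2R$ and $f_*E_t'=E_t$, so $E_t$ is effective if and only if $E_t'$ is. Any two compactifications are dominated by a third, which proves independence. The other claims follow by base change and by taking a product of compactifications.
\end{proof}

We call $D_i$ \emph{critical} if it attains the maximum in \eqref{defa}. Next we recall some facts about semisimple groups. For a finite Galois module $M$ over $\Q$, let $M^*$ be its Cartier dual, and let $\ker^1(M)\subset H^1(\Q,M)$ consist of the classes that are trivial at every place.

\begin{theorem}\label{facts}
Let $\bM$ be a connected semisimple $\Q$-group with fundamental group $\mu$.
\begin{enumerate}
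\item \cite[Chapters 6, 7]{PR} If $\mu=1$, then $\bM(\R)$ is connected, $H^1(\Q_p,\bM)=1$, and $H^1(\Q,\bM)\to H^1(\R,\bM)$ is bijective. If in addition no $\Q$-simple factor is compact over $\R$, then $\bM(\Q)$ is dense in $\bM(\A_f)$.
\item \cite{San,Kot2} The kernel of $H^1(\Q,\bM)\to\prod_vH^1(\Q_v,\bM)$ has $|\ker^1(\mu^*)|$ elements, and the Tamagawa number is $\tau(\bM)=|\mu^*(\Q)|/|\ker^1(\mu^*)|$.
\item \cite[Theorem 1.2, Proposition 2.6]{Kot1} The map $H^1(\Q,\bM)\to\bigoplus_{v\neq2}H^1(\Q_v,\bM)$ is onto.
\item \cite[\S7]{Bor} If $\mu=1$, then a homogeneous space of $\bM$ with connected semisimple geometric stabilizers has a rational point as soon as it has a real point.
\end{enumerate}
\end{theorem}

The group $\ker^1(\mu^*)$ is inflated from the splitting field of $\mu^*$, so its order is bounded in terms of $|\mu|$. Concerning (3), Kottwitz shows that a family of local classes is global when its invariants sum to zero in the dual of $\mu^*(\Q)$. The invariant at a finite place takes every value, so we can correct the sum at $2$.

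Let $S$ be a finite set of places containing $\infty$, the primes dividing $|M|$, and the primes at which $M$ ramifies. Let $H^1_S(M)\subset H^1(\Q,M)$ be the finite group of classes unramified outside $S$, and put
\[
\mathcal A_S(M)=\bigoplus_{v\in S}H^1(\Q_v,M)\oplus\bigoplus_{p\notin S}H^1(\Q_p,M)/H^1_\ur(\Q_p,M).
\]
The summands with $p\notin S$ have order at most $|M|$. Hence, for finite $\Sigma\supset S$,
\begin{equation}\label{selmer}
|H^1_\Sigma(M)|\leq|H^1_S(M)|\,|M|^{|\Sigma|}.
\end{equation}

\begin{theorem}[Poitou--Tate, {\cite[\S8.6]{NSW}}]\label{PT}
The image of $H^1(\Q,M)$ in $\mathcal A_S(M)$ is the annihilator of $H^1_S(M^*)$ under the sum of the local Tate pairings.
\end{theorem}

Finally, we need a Tauberian theorem.

\begin{lemma}\label{taub}
Let $F(s)=\sum_j\lambda_j^{-s}$, with $\lambda_j>0$, converge for $\re s>a>0$. Suppose that $F(s)=c(s-a)^{-b}+R(s)$ with $c>0$ and $b\geq1$. Suppose also that $R'(s)=O(|s-a|^{-b-1+\kappa})$ on bounded subsets of $\re s>a$, for some $0<\kappa<1$. Then $\#\{j:\lambda_j\leq T\}\sim c'T^a(\log T)^{b-1}$ with $c'>0$.
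\end{lemma}
\begin{proof}
Put $\Phi(s)=F(s+a)/(s+a)-c/(as^b)$. By the Ikehara--Ingham--Delange theorem \cite[\S II.7.5]{Ten}, the conclusion holds provided that, for each fixed $A$,
\[
u^{b-1}\int_{-A}^A|\Phi(2u+it)-\Phi(u+it)|\,dt\to0\qquad(u\to0^+).
\]
We have $\Phi'(s)=O(|s|^{-b-1+\kappa})$, so this quantity is $O(u^\kappa)$.
\end{proof}

\section{For pairs satisfying \eqref{star}}\label{sec3}
Replacing $\Gamma$ by a commensurable lattice changes the number of orbits and their volumes by bounded factors. So we fix an embedding $\bG\subset\SL_n$ and take
\[
K_p=\bG(\Q_p)\cap\SL_n(\Z_p),\qquad K=\prod_pK_p,\qquad\Gamma=\bG(\Q)\cap K.
\]
Implied constants, and the constant $C$, which may change from line to line, are independent of the prime $p$ and of the point $y$.

\subsection{Classification}
For a pair $(\bG,\bL)$ over $\Q$, put $Y^+=\bG(\R)y_0$. The form $B$ normalizes a Haar measure $m$ on $\bL_y(\Q_v)$ for each $y\in Y(\Q_v)$: it is the measure attached to the invariant form dual to a generator $w$ of $\wedge^h\fl_y$, multiplied by $|Q(w)|_v^{1/2}$. We define $m$ on $\bN_y(\Q_v)$ and $\bG(\Q_v)$ in the same way. The quotient measure on $Y(\Q_v)$ is $dy=|\Omega|_v^{1/2}$. For $y\in Y(\Q)$, the product of the measures $m$ is the Tamagawa measure of $\bL_y$, and we set
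\[
\vol(y)=m\big((\Gamma\cap\bL_y(\Q))\backslash\bL_y(\R)\big).
\]

Over $\overline\Q$, every pair is uniquely a product of indecomposable pairs. Indeed, the projections of $\fg$ onto its ideals that preserve $\Lie\bL$ form a Boolean algebra, and we take its atoms.

\begin{lemma}\label{class}
There are finitely many pairs $(\bG,\bL)$ over $\Q$ with the following properties.
\begin{enumerate}
\item There is a $\Gamma$-equivariant map $gH\mapsto y$ from the set of cosets for which $\Gamma gH$ is periodic onto the disjoint union of the sets $Y(\Q)\cap Y^+$. Its fibers have $[N_G(H):H]$ elements. We have $\bL_y(\R)^\circ=gHg^{-1}\times U_y$ with $U_y\subset U$, and $\vol(\Gamma gH)\asymp\vol(y)$.
\item Every indecomposable factor of $(\bG,\bL)$ has a Galois conjugate contained in $G_\C$. Consequently $a(\bG,\bL)=a$, and the pair inherits from $(G_\C,H_\C)$ condition \eqref{star}, as well as the hypotheses of Theorem \ref{thm2} when these hold.
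\end{enumerate}
\end{lemma}
\begin{proof}
By our assumption on $\bG$, the projection $\fg\to\Lie G$ is injective on rational vectors. In other words, $\Lie U$ contains no nonzero rational subspace.

Let $\Gamma gH$ be periodic, and put $H'=gHg^{-1}$ and $\Gamma'=\Gamma\cap(H'\times U)$. Let $\fl\subset\fg$ be the Lie algebra of the Zariski closure of $\Gamma'$. It is rational, and by Borel's density theorem $\fl_\R$ projects onto $\Lie H'$. The radical and the centralizer of $\fl$ are rational and project to zero in $\Lie G$, so both vanish. Since $H'$ has no compact factors, it follows that
\begin{equation}\label{split}
\fl_\R=\Lie H'\oplus\mathfrak c,\qquad\mathfrak c\subset\Lie U\text{ semisimple}.
\end{equation}
Conversely, a rational subalgebra satisfying \eqref{split} makes $\Gamma gH$ periodic, by the theorem of Borel and Harish-Chandra.

Such an $\fl$ is determined by $H'$. To see this, let $\mathfrak m\subset\fl$ be the smallest rational subspace whose real span contains $\Lie H'$. The $B$-orthogonal complement of $\mathfrak m$ in $\fl$ is rational and lies in $\Lie U$, so $\mathfrak m=\fl$. As $\Lie U$ has finitely many $U$-conjugacy classes of semisimple subalgebras, the algebras $\fl_\R$ fall into finitely many $\bG(\R)$-conjugacy classes. We choose one $\bL$ for each class that occurs. Finally, $\Gamma\cap\bL_y(\R)^\circ\subset\Gamma'\subset\bN_y(\R)$, which gives the comparison of volumes. This proves (1).

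The Galois group permutes the indecomposable factors. By \eqref{split}, each lies in $G_\C$ or in the complexification of $U$, and those in $G_\C$ make up a conjugate of $(G_\C,H_\C)$. A Galois orbit that avoids $G_\C$ would give a nonzero rational ideal in $\Lie U$. Now (2) follows from Lemma \ref{lema}, since the hypotheses in question can be checked factor by factor.
\end{proof}

From now on we fix one of these pairs. For $y\in Y(\Q)\cap Y^+$, no $\Q$-simple factor of $\bL_y$ is compact over $\R$, because its Lie algebra would lie in $\Lie U$.

The map $X\to Y$ is a $W$-torsor, so each $y\in Y(k)$ has a class $\sigma(y)\in H^1(k,W)$. For $\sigma\in H^1(k,W)$, let $X_\sigma\to Y$ be the twisted torsor. Its $k$-points map onto $\{y:\sigma(y)=\sigma\}$, with fibers of size $|W(k)|$. It is a homogeneous space of $\bG$, and a point above $y$ has stabilizer $\bL_y$. Functions of $y$ will also be regarded as functions on $X_\sigma$.

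Choose a finite set $S$ of places, containing $\infty$, $2$, and the primes dividing the orders of $W$, $\mu$ and the center of $\bG$. We take $S$ large enough that the objects above have good reduction outside $S$. In particular, $\bG$ and $\bL$ extend to semisimple group schemes, $X\to Y$ to a finite \'etale torsor, and $\overline Y$ to a smooth projective scheme with relative normal crossings boundary, on which the formulas for the divisors of $Q$ and $\Omega$ remain valid. By Lang's theorem and Hensel's lemma,
\begin{equation}\label{lang}
X_\sigma(\Z_p)\text{ is a single nonempty }K_p\text{-orbit if }p\notin S\text{ and }\sigma\text{ is unramified at }p.
\end{equation}

\subsection{Volume computation through integral models}
For $y\in Y(\Q_p)$, let $w_y$ be the exterior product of a basis of $\fl_y\cap M_n(\Z_p)$, and put
\[
\delta_p(y)=|Q(w_y)|_p^{-1/2}\geq1,\qquad\beta_p(y)=m(K_p\cap\bL_y(\Q_p)).
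\]
Both functions are $K_p$-invariant. For $p\notin S$, we have $\delta_p(y)=1$ exactly when $y\in Y(\Z_p)$. Let $\cL_y$ be the schematic closure of $\bL_y$ in $\SL_{n,\Z_p}$.

\begin{lemma}\label{local}
We have $\beta_p(y)\asymp\delta_p(y)^{-1}$ for all $p$ and all $y\in Y(\Q_p)$. After enlarging $S$, the scheme $\cL_y$ is smooth for all $p\notin S$ and all $y$, and
\begin{equation}\label{weil}
\beta_p(y)\delta_p(y)=p^{-h}|\cL_y(\F_p)|.
\end{equation}
If moreover $y\in Y(\Z_p)$, then $\beta_p(y)=1+O(p^{-2})$.
\end{lemma}
\begin{proof}
The groups $\bL_y$ are geometrically conjugate, so they have the same degree $e$ as subvarieties of $M_n$. The closure of $\bL_y$ in $\mathbb P^{n^2}_{\Z_p}$ is flat, so its special fiber has dimension $h$ and degree $e$. Hence the special fiber of the flat group scheme $\cL_y$ has at most $e$ geometric components, each of multiplicity at most $e$.

The completed local ring of a group scheme of finite type over $\overline\F_p$ has the form
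\[
\overline\F_p[[x_1,\dots,x_k]]/(x_1^{p^{n_1}},\dots,x_j^{p^{n_j}})
\]
by \cite[III, \S3, no.~6]{DG}. A non-smooth group scheme therefore has multiplicity at least $p$. It follows that $\cL_y$ is smooth when $p>e$. Its Lie algebra is then $\fl_y\cap M_n(\Z_p)$, and \eqref{weil} is Weil's formula for the measure of $\cL_y(\Z_p)$. A connected linear group of dimension $h$ over $\F_p$ has between $(p-1)^h$ and $(p+1)^h$ points \cite[Lemma 3.5]{Nori}, so \eqref{weil} lies between $2^{-h}$ and $2^he$. If $y\in Y(\Z_p)$, the special fiber is connected and semisimple, and has $p^h(1+O(p^{-2}))$ points.

For each of the finitely many remaining primes, the exponential maps $p^2(\fl_y\cap M_n(\Z_p))$ onto $\bL_y(\Q_p)\cap(1+p^2M_n(\Z_p))$ and preserves measure. This group has measure $p^{-2h}\delta_p(y)^{-1}$, and index at most $p^{2n^2}$ in $K_p\cap\bL_y(\Q_p)$.
\end{proof}

For $y\in Y(\Q)$, the \emph{discriminant} is the positive integer $\disc(y)=\prod_p\delta_p(y)^2$. Put
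\[
S_y=S\cup\{p:p\mid\disc(y)\},\qquad K_y=K\cap\bL_y(\A_f),\qquad c(y)=|\bL_y(\Q)\backslash\bL_y(\A_f)/K_y|.
\]
Note that $\sigma(y)$ is unramified outside $S_y$.

\begin{theorem}\label{volume}
For $y\in Y(\Q)\cap Y^+$ we have $c(y)\leq C^{|S_y|}$ and
\[
C^{-|S_y|}\disc(y)^{1/2}\leq\vol(y)\leq C^{|S_y|}\disc(y)^{1/2}.
\]
\end{theorem}
\begin{proof}
Let $\widetilde\bL_y\to\bL_y$ be the simply connected cover, with kernel $\mu_y$. The image of $\widetilde\bL_y(\A_f)$ is normal in $\bL_y(\A_f)$. By Theorem \ref{facts}(1), the quotient is the restricted product of the groups $H^1(\Q_p,\mu_y)$. By strong approximation, the double cosets counted by $c(y)$ form the quotient of this abelian group by the images of $\bL_y(\Q)$ and $K_y$. In particular they contribute equally to the Tamagawa number, so
\begin{equation}\label{tam}
\vol(y)\prod_p\beta_p(y)=\tau(\bL_y)/c(y).
\end{equation}

The image of $K_y$ contains $H^1_\ur(\Q_p,\mu_y)$ for $p\notin S_y$, by Lang's theorem. The image of $\bL_y(\Q)$ contains all classes of $H^1(\Q,\mu_y)$ that are trivial at $\infty$, by Theorem \ref{facts}(1). So $c(y)$ is at most the order of the cokernel of $H^1(\Q,\mu_y)\to\mathcal A_{S_y}(\mu_y)$, and Theorem \ref{PT} gives $c(y)\leq|H^1_{S_y}(\mu_y^*)|$.

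Now $\mu_y$ is the twist of $\mu$ by $\sigma(y)$. Let $I$ be the augmentation ideal of $\Z[W]$. By \eqref{star}, the Galois-stable filtration $I^j\mu$ terminates at zero, and twisting does not change its quotients. Thus $\mu_y^*$ has a filtration whose quotients are Galois modules independent of $y$. Applying \eqref{selmer} to these gives $c(y)\leq C^{|S_y|}$. The estimate for $\vol(y)$ follows from \eqref{tam}, Lemma \ref{local} and Theorem \ref{facts}(2).
\end{proof}

\subsection{Counting the orbits by volume}
Let $o_p(j)$ be the number of $K_p$-orbits in $\{y\in Y(\Q_p):\delta_p(y)^2=p^j\}$. Fix a critical component $D$, with invariants $d$ and $r$, and a Galois number field $E$ over which $D$ is defined.

\begin{lemma}\label{orbits}
We have $\sum_{j\geq0}o_p(j)p^{-aj/2}<\infty$ for every $p$, and
\begin{equation}\label{upper}
\sum_{j\geq1}o_p(j)p^{-aj/2}\ll p^{-1}.
\end{equation}
For all large $p$ that split completely in $E$,
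\begin{equation}\label{lower}
o_p(d)\gg p^{ad/2-1}.
\end{equation}
Moreover, $a>0$.
\end{lemma}
\begin{proof}
The orbit $K_py$ has measure $m(K_p)/m(K_p\cap\bN_y(\Q_p))$, which is $\asymp\delta_p(y)$ by Lemma \ref{local}. Therefore
\[
o_p(j)\asymp p^{-j/2}\int_{\delta_p(y)^2=p^j}dy.
\]
For $p\notin S$, let $\lambda_p$ be the canonical measure on $\overline Y(\Z_p)$, which gives mass $p^{-\nu}$ to each residue disc. On a residue disc, let $z_i$ be integral local equations, over an unramified extension, of the components $D_i$ through its reduction. By the definition of $d_i$ and $r_i$,
\begin{equation}\label{density}
\delta_p(y)^{-1-s}\,dy=\prod_i|z_i|_p^{\epsilon_i(s)}\,d\lambda_p,\qquad\epsilon_i(s)=\frac{(1+s)d_i-r_i}{2}.
\end{equation}
All $\epsilon_i(a)$ are nonnegative, so at $s=a$ this density is at most $1$. The set $\{\delta_p>1\}$ lies in $O(p^{\nu-1})$ discs, which proves \eqref{upper} for $p\notin S$. For $p\in S$, formula \eqref{density} holds locally on the compact manifold $\overline Y(\Q_p)$ up to bounded factors, with $\lambda_p$ any smooth positive measure. So the sum is finite.

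If $p$ is large and splits completely in $E$, then by the Lang--Weil estimate $D$ has $\gg p^{\nu-1}$ points over $\F_p$ that lie on no other component. In the disc of such a point, consider the set where the equation of $D$ has valuation $1$. On this set $\delta_p^2=p^d$, and its $dy$-measure is $\asymp p^{r/2-\nu}$. Hence $o_p(d)\gg p^{r/2-1-d/2}$, which is \eqref{lower}. In particular $o_p(d)\geq1$ for infinitely many $p$, and \eqref{upper} forces $a\geq2/d$.
\end{proof}

The next two lemmas compare local and global orbits.

\begin{lemma}\label{genus}
For $y\in Y(\Q)\cap Y^+$, the set $Y(\Q)\cap Y^+\cap Ky$ consists of at most $C^{|S_y|}$ orbits of $\Gamma$.
\end{lemma}
\begin{proof}
The points of this set have classes in $H^1_{S_y}(W)$, so by \eqref{selmer} we may fix the class $\sigma$ and lift the points to $X_\sigma(\Q)$. The preimage of $K_py$ in $X_\sigma(\Q_p)$ consists of at most $|W|$ orbits of $K_p$. By \eqref{lang} it is a single orbit when $p\notin S_y$. So we may also fix the $K$-orbit in $X_\sigma(\A_f)$.

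The number of $\bG(\R)$-orbits in $X_\sigma(\R)$ is bounded. By Theorem \ref{facts}(2), so is the number of $\bG(\Q)$-orbits of rational points in one $\bG(\A)$-orbit. It remains to count the $\Gamma$-orbits in $\bG(\Q)x\cap Kx$, where $x$ is one of our lifts, say above $y'$. The $\Gamma$-orbit of a point $\gamma x=kx$ is determined by the class of $\gamma^{-1}k$ in $\bL_{y'}(\Q)\backslash\bL_{y'}(\A_f)/K_{y'}$. Since $S_{y'}=S_y$, Theorem \ref{volume} completes the proof.
\end{proof}

\begin{lemma}\label{realize}
There are a finite set $S'\supset S$, and a set $\mathcal P$ of primes outside $S'$ that split completely in $E$ and have positive natural density, with the following property. For $p\in\mathcal P$, every $K_p$-orbit in $Y(\Q_p)$ contains a point $y\in Y(\Q)\cap Y^+$ with $S_y\subset S'\cup\{p\}$ and $\disc(y)\ll\delta_p(y)^2$.
\end{lemma}
\begin{proof}
We first choose $S'$ and $\mathcal P$ so that, for $p\in\mathcal P$, each class in $H^1(\Q_p,W)$ comes from a global class that is trivial at $\infty$ and unramified outside $S'\cup\{p\}$.

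Enlarge $E$ so that it splits $W$ and $W^*$ and kills the finite group $H^1_S(W^*)$. If $p\notin S$ splits completely in $E$, then $H^1_S(W^*)$ restricts to zero at $p$. By Theorem \ref{PT}, each coset of $H^1_\ur(\Q_p,W)$ then contains the restriction of a global class that is trivial on $S$ and unramified away from $p$.

To adjust the unramified part, fix one such prime $p_0$. The map
\[
H^1(\Q,W)\to H^1(\R,W)\oplus H^1(\Q_{p_0},W)
\]
is onto, because both places have cyclic decomposition groups in the splitting field of $W^*$ \cite[\S9.2]{NSW}. So for each $w\in W(\overline\Q)$ there is a class $\rho_w$, trivial at $\infty$ and unramified at $p_0$, whose value on a fixed Frobenius element at $p_0$ is $w$. Let $E'$ be the smallest extension of $E$ that kills all $\rho_w$. It is Galois over $\Q$ and unramified at $p_0$. Let $S'$ consist of $S$ and the primes ramified in $E'$. Let $\mathcal P$ consist of the primes outside $S'$ having the same Frobenius class in $E'$ as $p_0$. For $p\in\mathcal P$ the restrictions of the $\rho_w$ exhaust $H^1_\ur(\Q_p,W)$, as required.

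Now let $p\in\mathcal P$ and $y_p\in Y(\Q_p)$, and choose a global class $\sigma$ as above that restricts to $\sigma(y_p)$. Then $X_\sigma$ has a real point $x_\infty$ above $y_0$ and a $\Q_p$-point $x_p$ above $y_p$. By \eqref{lang}, it has an integral point $x_\ell$ at each prime $\ell\notin S'\cup\{p\}$. By Theorem \ref{facts}(4) it has a rational point, whose stabilizer we call $\bM$.

The orbits $\bG(\Q_v)x_v$ define classes in $H^1(\Q_v,\bM)$, almost all of which are trivial. Since $2\in S'$, Theorem \ref{facts}(3) gives a global class with these localizations. Its image in $H^1(\Q,\bG)$ is trivial at $\infty$, and hence trivial. It therefore corresponds to a point $x\in X_\sigma(\Q)$ that lies in all the orbits $\bG(\Q_v)x_v$.

For each prime $\ell\in S'$ there are finitely many $\bG(\Q_\ell)$-orbits in $Y(\Q_\ell)$ \cite[\S6.4]{PR}, and we fix representatives independently of $p$. By strong approximation for $\bG$, we can translate $x$ by $\bG(\Q)$ so that its image $y$ lies in $K_py_p$, in the $K_\ell$-orbit of a representative for each prime $\ell\in S'$, and in $Y(\Z_\ell)$ for all other $\ell$. This $y$ has the required properties.
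\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{class}, it suffices to count the $\Gamma$-orbits in $Y(\Q)\cap Y^+$ with $\vol(y)\leq T$. Since $C^{|S_y|}\ll\disc(y)^{1/6}$, Theorem \ref{volume} shows that these have $\disc(y)\leq CT^3$. By Theorem \ref{volume} and Lemmas \ref{genus} and \ref{orbits}, their number is at most
\[
T^a\sum_{\disc(y)\leq CT^3}\vol(y)^{-a}
\ll T^a\prod_{\substack{p\leq CT^3\\ p\notin S}}\Big(1+C\sum_{j\geq1}o_p(j)p^{-aj/2}\Big)
\ll T^a(\log T)^C.
\]

For the lower bound, Lemma \ref{realize} and Theorem \ref{volume} give, for each $p\in\mathcal P$, at least $o_p(d)$ orbits with $\vol(y)\leq Cp^{d/2}$. Different primes give different orbits, because $p$ is the only prime outside $S'$ dividing the discriminant. By \eqref{lower} and Chebotarev's theorem, the number of orbits is
\[
\gg\sum_{\substack{p\in\mathcal P\\ Cp^{d/2}\leq T}}p^{ad/2-1}\gg\frac{T^a}{\log T}.\qedhere
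\]
\end{proof}

\section{For simply connected subgroups}
In this section we assume the hypotheses of Theorem \ref{thm2}, which imply \eqref{star}. Lemma \ref{class} applies to $\Gamma=\bG(\Q)\cap K$ with the same proof, and it is enough to treat one of its pairs. Thus $\bL$ is simply connected, and the center $Z(\bG)$ maps onto $W$. Enlarge $S$ so that $K=K_S\times\prod_{p\notin S}K_p$, where $K_S\subset\bG(\Q_S)$ and $\Q_S$ is the product of the $\Q_p$ over the primes in $S$. Let
\[
F(s)=\sum\vol(\Gamma gH)^{-s},
\]
summed over the periodic orbits belonging to our pair. By Theorem \ref{thm1}, it converges for $\re s>a$.

\subsection{A finite sum of Euler products}
For $p\notin S$ and $\sigma\in H^1(\Q_p,W)$, put
\begin{equation}\label{Fp}
F_p(\sigma,s)=\sum_{x\in K_p\backslash X_\sigma(\Q_p)}\beta_p(x)^s
=\frac{|W(\Q_p)|}{m(K_p)}\int_{\sigma(y)=\sigma}\beta_p(y)^{1+s}\,dy.
\end{equation}
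The second equality holds because $K_px$ has measure $m(K_p)/\beta_p(x)$. For $\sigma\in\bigoplus_{v\in S}H^1(\Q_v,W)$, define $F_S(\sigma,s)$ to be zero unless $\sigma_\infty=0$. In that case it is the sum of $m(K_S\cap\bL_x(\Q_S))^s$ over $x\in K_S\backslash X_\sigma(\Q_S)$.

Let $\Lambda=H^1_S(W^*)$. We regard its elements as complex characters of $\mathcal A_S(W)$.

\begin{lemma}\label{euler}
The function $F_p(\sigma,s)$ depends only on $\sigma$ modulo $H^1_\ur(\Q_p,W)$. There are $c_1,c_2>0$ such that $F(s)=c_1c_2^s\sum_{\chi\in\Lambda}\widehat F(\chi,s)$ for $\re s>a$, where
\begin{equation}\label{hat}
\widehat F(\chi,s)=\sum_{\sigma\in\mathcal A_S(W)}\chi(\sigma)F_S(\sigma_S,s)\prod_{p\notin S}F_p(\sigma_p,s).
\end{equation}
This is an Euler product, whose factor at $p\notin S$ is
\[
\widehat F_p(\chi,s)=\frac1{m(K_p)}\int_{Y(\Q_p)}\chi(\sigma(y))\,\beta_p(y)^{1+s}\,dy.
\]
\end{lemma}
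\begin{proof}
An element $g\in\bG^{\mathrm{ad}}(\Z_p)$ acts on $Y(\Q_p)$ preserving $dy$ and $\beta_p$. It shifts $\sigma(y)$ by the image of $g$ under
\[
\bG^{\mathrm{ad}}(\Z_p)\to H^1_\ur(\Q_p,Z(\bG))\to H^1_\ur(\Q_p,W).
\]
The first map is onto by Lang's theorem. The second is onto because $H^1_\ur$ is the group of Frobenius coinvariants. By \eqref{Fp}, this proves the first claim.

Let $X_\sigma(\Q)^+$ be the set of rational points above $Y^+$. Both the set of periodic cosets $gH$ and the disjoint union of the $X_\sigma(\Q)^+$ map onto $Y(\Q)\cap Y^+$, with fibers of constant size. We claim that in both sets the stabilizer in $\Gamma$ of a point above $y$ is $\Gamma\cap\bL_y(\Q)$. Only the first case needs proof. The group $\bL_y(\R)$ is connected, so it fixes $gH$. Conversely, if $\gamma\in\Gamma$ fixes $gH$, its class in $(\bN_y/\bL_y)(\Q)$ is trivial in every indecomposable factor contained in $G_\C$. This class is Galois invariant, so it is trivial by Lemma \ref{class}(2).

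It follows that the numbers of $\Gamma$-orbits above $\Gamma y$ in the two sets are in a constant ratio, and that $\vol(\Gamma gH)$ is a constant multiple of $\vol(y)$. Strong approximation and $\tau(\bL_y)=1$ give $\vol(y)=m(K\cap\bL_y(\A_f))^{-1}$.

The set $X_\sigma(\Q)^+$ is empty unless $\sigma_\infty=0$. If $\sigma_\infty=0$, then by Theorem \ref{facts}(1) and (4) its $\bG(\Q)$-orbits correspond bijectively to the $\bG(\R)$-orbits in $X(\R)$ above $Y^+$. Their number does not depend on $\sigma$. For each such orbit $\bG(\Q)x$, Theorem \ref{facts}(1) and \eqref{lang} give
\[
\Gamma\backslash\bG(\Q)/\bL_x(\Q)=K\backslash\bG(\A_f)/\bL_x(\A_f)=K\backslash X_\sigma(\A_f).
\]
Hence, up to a factor $c_1c_2^s$, the function $F(s)$ is the sum of $F_S(\sigma_S,s)\prod_{p\notin S}F_p(\sigma_p,s)$ over $\sigma\in H^1(\Q,W)$. The map $H^1(\Q,W)\to\mathcal A_S(W)$ has finite kernel, and its image is the annihilator of $\Lambda$ by Theorem \ref{PT}. So the formula follows from orthogonality of characters. The series \eqref{hat} converges absolutely for $\re s>a$ by Lemmas \ref{local} and \ref{orbits}. The expression for $\widehat F_p$ follows from \eqref{Fp} and $|H^1_\ur(\Q_p,W)|=|W(\Q_p)|$.
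\end{proof}

\subsection{The asymptotic formula}
Let $\alpha$ run over the Galois orbits of critical components. Choose a member $D_\alpha$ of each, with field of definition $k_\alpha$ and multiplicity $d_\alpha$. A function of the primes $\mathfrak p$ of $k_\alpha$ is called \emph{frobenian} if, outside a finite set, it depends only on the Frobenius class of $\mathfrak p$ in a fixed finite Galois extension.

\begin{lemma}\label{expand}
There is $\eta>0$ such that each local factor of $\widehat F(\chi,s)$, including the factor at $S$, is holomorphic for $\re s>a-\eta$. Uniformly on bounded subsets of this half plane,
\[
\widehat F_p(\chi,s)=1+\sum_\alpha\ \sum_{\substack{\mathfrak p\text{ in }k_\alpha\\ N\mathfrak p=p}}\chi_\alpha(\mathfrak p)f_\alpha(\mathfrak p,s)\,p^{-1-d_\alpha(s-a)/2}+O(p^{-1-\eta}).
\]
Here $\chi\mapsto\chi_\alpha$ is a homomorphism from $\Lambda$ to the group of characters of $\mathrm{Gal}(\overline\Q/k_\alpha)$. The function $f_\alpha(\mathfrak p,s)=\sum_{k\geq1}f_{\alpha,k}(\mathfrak p)k^{1+s}$ is a finite sum, in which the $f_{\alpha,k}$ are nonnegative frobenian functions with $\sum_kf_{\alpha,k}=1$.
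\end{lemma}
\begin{proof}
We use \eqref{density} together with $\beta_p\delta_p\asymp1$. In our half plane $\epsilon_i(\re s)\geq-\eta d_i/2$. Since the boundary has normal crossings, the local integrals converge absolutely when $\eta$ is small. This proves holomorphy, also at $S$, because $K_S$ is commensurable with $\prod_{p\in S}K_p$. For the expansion we may assume that $p$ is large.

The groups $\bL_y$ form a subgroup scheme of $\SL_n\times Y$. Let $\cL$ be its closure in $\SL_n\times\overline Y$. The local rings of $\overline Y$ at the generic points of the boundary are discrete valuation rings. Over them $\cL$ is a flat group scheme, and it is smooth because the residue characteristic is zero. So $\cL$ is a smooth group scheme over an open set $V\supset Y$, defined over $\Q$, whose complement has codimension at least $2$. We may arrange that the $D_i\cap V$ are disjoint, and that over them the component groups of the fibers form a finite \'etale group scheme $\Pi$. All of this spreads out to large $p$. If $y\in Y(\Q_p)$ reduces to a boundary point $z\in V(\F_p)$, then the pullback of $\cL$ to $\Z_p$ is flat, so it equals $\cL_y$. By \eqref{weil} and Lang's theorem,
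\begin{equation}\label{comp}
\beta_p(y)\delta_p(y)=|\Pi_z(\F_p)|\,(1+O(p^{-1})).
\end{equation}

We now split the integral into residue discs. By \eqref{lang} and the invariance under $\bG^{\mathrm{ad}}(\Z_p)$, the set $Y(\Z_p)$ contributes $\beta_p(y_0)^s=1+O(p^{-2})$. The $O(p^{\nu-2})$ discs outside $V$ contribute $O(p^{-2+O(\eta)})$. The points that reduce to $D_i\cap V$, and at which $z_i$ has valuation $j$, contribute $O(p^{-j(1+\epsilon_i(\re s))})$. For small $\eta$ all these boundary terms are absorbed in the error, except those with $j=1$ and $D_i$ critical. The critical components defined over $\Q_p$ correspond to the pairs $(\alpha,\mathfrak p)$ with $N\mathfrak p=p$. Let $R_{\alpha,\mathfrak p}\subset Y(\Q_p)$ be the corresponding set with $j=1$.

The inertia of the cover $X\to Y$ along $D_\alpha$ is a homomorphism $\iota_\alpha:\widehat\Z(1)\to W$ defined over $k_\alpha$. For $y\in R_{\alpha,\mathfrak p}$, Abhyankar's lemma shows that the restriction of $\sigma(y)$ to tame inertia is $\iota_\alpha$. The dual map $W^*\to\Q/\Z$ sends $\chi$ to a character $\chi_\alpha$ of $\mathrm{Gal}(\overline\Q/k_\alpha)$. Since $\chi$ is unramified at $p$, the formula for the tame pairing gives $\chi(\sigma(y))=\chi_\alpha(\mathfrak p)$ on $R_{\alpha,\mathfrak p}$, with the appropriate sign convention.

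By \eqref{density}, \eqref{comp} and $m(K_p)=1+O(p^{-2})$, the set $R_{\alpha,\mathfrak p}$ therefore contributes
\[
\chi_\alpha(\mathfrak p)\,p^{-1-d_\alpha(s-a)/2}\Big(p^{1-\nu}\sum_{z\in(D_\alpha\cap V)(\F_{\mathfrak p})}|\Pi_z(\F_{\mathfrak p})|^{1+s}+O(p^{-1})\Big).
\]
Apply the geometric Chebotarev theorem \cite[Chapter 9]{Serre} to a Galois cover of $D_\alpha\cap V$ that splits $\Pi$. It shows that the number of $z$ with $|\Pi_z(\F_{\mathfrak p})|=k$ is $p^{\nu-1}(f_{\alpha,k}(\mathfrak p)+O(p^{-1/2}))$, where $f_{\alpha,k}(\mathfrak p)$ depends only on the Frobenius class of $\mathfrak p$ in the constant field of the cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\phi$ be a frobenian function with mean $\langle\phi\rangle$. By the standard properties of Artin $L$-functions, $\sum_{\mathfrak p}\phi(\mathfrak p)N\mathfrak p^{-u}+\langle\phi\rangle\log(u-1)$ extends holomorphically to a neighborhood of $\re u\geq1$. So Lemma \ref{expand} gives
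\[
\widehat F(\chi,s)=(s-a)^{-b_\chi(s)}g_\chi(s),\qquad b_\chi(s)=\sum_\alpha\langle\chi_\alpha f_\alpha(\cdot,s)\rangle,
\]
where $b_\chi$ is entire and $g_\chi$ is holomorphic on a neighborhood of $\re s\geq a$. Put
\[
b=\sum_\alpha\langle f_\alpha(\cdot,a)\rangle\geq1,
\]
and let $\Lambda_0\subset\Lambda$ be the subgroup on which all $\chi_\alpha$ are trivial. Since $f_\alpha(\cdot,a)\geq1$, we have $b_\chi(a)=b$ for $\chi\in\Lambda_0$, and $\re b_\chi(a)<b$ for the other $\chi$. Near $s=a$, the function $(s-a)^{b_\chi(a)-b_\chi(s)}$ is $1+O(|(s-a)\log(s-a)|)$, and its derivative is $O(|\log(s-a)|)$. Hence $F$ has the form required in Lemma \ref{taub}, with
\[
c=c_1c_2^a\sum_{\chi\in\Lambda_0}g_\chi(a).
\]

It remains to show that $c>0$. For real $s>a$, the sum $\sum_{\chi\in\Lambda_0}\widehat F(\chi,s)$ equals $|\Lambda_0|$ times the sum of the nonnegative terms $F_S\prod_pF_p$ over the $\sigma\in\mathcal A_S(W)$ annihilated by $\Lambda_0$. Keep only the terms with $\sigma_S=0$. At $p\notin S$, keep only the contribution of $Y(\Z_p)$ and, for large $p$, of the sets $R_{\alpha,\mathfrak p}$. The classes of all these points are annihilated by $\Lambda_0$. What remains is an Euler product with positive factors, which satisfy the expansion of Lemma \ref{expand} for the trivial character. It is therefore $\gg(s-a)^{-b}$ as $s\to a^+$, and $c>0$.

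Lemma \ref{taub} now gives the asymptotic formula for our pair, and we sum over the finitely many pairs.
\end{proof}

\section{Computation of the exponent}
\subsection{Symmetric subgroups}
\begin{proof}[Proof of Theorem \ref{thm3}(1)]
Let $\theta$ be the involution, and let $A$ be a maximal torus among those inverted by $\theta$. Let $\fg_\alpha$ be the restricted root spaces, and put $m_\alpha=\dim\fg_\alpha$. Then $Y$ is the symmetric variety of adjoint type, and we take $\overline Y$ to be its wonderful compactification \cite{DP}. This has an open cell $U^-\times\A^\ell$ whose translates cover $\overline Y$, where $U^-$ is the unipotent group of the negative restricted roots. The point $uty_0$, with $u\in U^-$ and $t\in A$, has coordinates $u$ and $z_i=\alpha_i(t)^{-2}$. The boundary components are the closures of the sets $\{z_i=0\}$.

The Lie algebra $\fl_{ty_0}$ has a basis consisting of vectors that centralize $A$ and do not depend on $t$, together with the vectors $\xi+\alpha(t)^{-2}\theta\xi$, where $\xi$ runs over bases of the $\fg_\alpha$ with $\alpha>0$. These vectors are polynomial in the $z_i$ and remain independent on all of $\A^\ell$. So the map to $\mathbb P(\wedge^h\fg)$ extends to $\overline Y$. The Gram matrix of this basis is block diagonal, and for $\xi,\xi'\in\fg_\alpha$ we have
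\[
B\big(\xi+\alpha(t)^{-2}\theta\xi,\ \xi'+\alpha(t)^{-2}\theta\xi'\big)=2\alpha(t)^{-2}B(\xi,\theta\xi').
\]
Its determinant is thus a nonzero constant times $\prod_{\alpha>0}\alpha(t)^{-2m_\alpha}=\prod_iz_i^{k_i}$, so $d_i=k_i$.

The determinant of $\mathrm{Ad}(t^{-1})$ on $\Lie U^-$ is $\prod_{\alpha>0}\alpha(t)^{m_\alpha}$. By invariance, $\Omega$ is a constant multiple of
\[
\prod_iz_i^{-k_i}\Big(du\wedge\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_\ell}{z_\ell}\Big)^{\otimes2}.
\]
Hence $r_i=k_i+2$, and $a=\max_i2/k_i$.
\end{proof}

The three examples following Theorem \ref{thm3} have restricted root system $A_{n-1}$, with multiplicity $m=1,2,4$ respectively, so $\min_ik_i=m(n-1)$.

\subsection{Diagonal subgroups}
\begin{proof}[Proof of Theorem \ref{thm3}(2)]
We apply Lemma \ref{orbits} to $\bG=\SL_2^n$ over $\Q$, with $p$ large. Here $Y(\Q_p)=\PGL_2(\Q_p)^n/\PGL_2(\Q_p)$. So the $\PGL_2(\Z_p)^n$-orbits in $Y(\Q_p)$ are the classes of $n$-tuples of vertices of the Bruhat--Tits tree modulo $\PGL_2(\Q_p)$. Each class splits into at most $2^n$ orbits of $K_p$. The number $\delta_p$ is the covolume, relative to $\mathfrak{sl}_2(\Z_p)$, of the lattice of trace zero matrices that preserve the $n$ lattice classes.

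Given a tuple, choose two of its vertices $u,v$ at maximal distance. Choose a vertex $w$ of the tuple whose distance $k$ from the path $[u,v]$ is maximal. By the choice of $u$ and $v$, the path has length $2k+l$ with $l\geq0$, and the whole tuple lies within distance $k$ of its middle segment $J$ of length $l$. Let $\mathcal O$ be the Eichler order of $J$, which has level $p^l$.

Choose coordinates in which $[u,v]$ lies in the standard apartment, the projection of $w$ to it is $\Z_p^2$, and $w$ is the lattice $\Z_p(1,1)+p^k\Z_p^2$. A matrix preserving $u$ and $v$ has off-diagonal entries divisible by $p^k$. It also preserves $w$ exactly when its diagonal entries are congruent modulo $p^k$. So the matrices preserving $u,v,w$ form the order $\Z_p+p^k\mathcal O$. This order preserves every vertex within distance $k$ of $J$, and hence the whole tuple. Therefore $\delta_p=p^{3k+l}$.

Fix $k$ and $l$. The group $\PGL_2(\Q_p)$ is transitive on segments of length $l$, and $O(p^{kn})$ tuples give rise to a fixed segment $J$. Each has an $\mathcal O^\times$-orbit of size $[\mathcal O^\times:(\Z_p+p^k\mathcal O)^\times]\asymp p^{3k}$. So there are $O(p^{k(n-3)})$ classes with these invariants. By \eqref{lower}, for some $(k,l)$ with $3k+l=d/2>0$ we have
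\[
a\leq\frac{1+k(n-3)}{3k+l}\leq\max\Big\{1,\frac{n-2}3\Big\}.
\]

Conversely, a tuple supported on the two ends of an edge has $\delta_p=p$, so \eqref{upper} gives $a\geq1$. For $n\geq3$, the tuples of $n$ distinct neighbors of a vertex give $\gg p^{n-3}$ classes with $\delta_p=p^3$, so \eqref{upper} gives $a\geq(n-2)/3$.
\end{proof}

\end{document}
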